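\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\newtheorem*{theorem}{Theorem}
\newtheorem*{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\step}[1]{\par\bigskip\noindent\textbf{#1}.\par\nobreak\medskip}

\begin{document}

\title{Brody curves in towers of curves over abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lang's conjecture on hyperbolicity for the projective varieties, of any dimension, which map to an abelian variety with fibres of dimension at most one.
\end{abstract}

\keywords{Hyperbolicity, Brody curves, abelian varieties}
\subjclass[2020]{32Q45, 32H30}
\maketitle

\section{Introduction}

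Let $X$ be a complex projective variety, possibly singular. An \emph{entire curve} in $X$ is a nonconstant holomorphic map $\C\to X$. It is a \emph{Brody curve} if its derivative is bounded. The variety is Kobayashi hyperbolic exactly when it contains no Brody curve \cite{Br}. The obvious Brody curves are the \emph{linear} ones, obtained by composing a line $t\mapsto a+tv$ of an abelian variety with a morphism to $X$. Lang conjectured that they are the only obstruction to hyperbolicity \cite{La}.

Call $X$ a \emph{tower} if there are morphisms of projective varieties
$$X=X_r\to X_{r-1}\to\dots\to X_0=A,$$
with $A$ an abelian variety, whose fibres have dimension at most one and contain no curve of geometric genus $0$ or $1$. These morphisms need not be surjective, flat or smooth.

\begin{theorem}
Every Brody curve in a tower is linear.
\end{theorem}

\begin{corollary}
Let $X$ be a projective variety which maps to an abelian variety, or more generally to a tower, with fibres of dimension at most one. The following are equivalent.

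\emph{(a)} $X$ is Kobayashi hyperbolic.

\emph{(b)} Every morphism from an abelian variety to $X$ is constant.

\emph{(c)} Every irreducible subvariety of $X$ is of general type.
\end{corollary}

\begin{corollary}
Let $X$ be a projective manifold. Suppose that some representation $\pi_1(X)\to GL_n(\C)$ has infinite image on the fundamental group of the normalization of each irreducible surface of $X$. Then \emph{(a)} and \emph{(b)} are equivalent.
\end{corollary}

Algebraic hyperbolicity implies (b), so these varieties also satisfy Demailly's conjecture that algebraic and Kobayashi hyperbolicity coincide \cite{De}. Corollary 1 applies for instance to every finite cover of $A\times\PP^1$. The theorem makes no claim about entire curves with unbounded derivative.

For subvarieties of $A$ these results go back to Green \cite{Gr}. The closest earlier work is that of Noguchi, Winkelmann and Yamanoi \cite{NWY}, \cite{Y3}, which deals with all entire curves but requires $X\to A$ to be finite or generically finite. Likewise, the results based on linear representations ask for an infinite image on curves and not only on surfaces (see \cite{Y2} and the survey \cite{Dg}). In dimension two Lang's conjecture was proved when the irregularity is at least two (see \cite{Lu}) and when $c_1^2>c_2$ \cite{McQ}. The implication from (a) to (c) has recently been announced for all varieties \cite{QT}. Our concern is the opposite direction, where an abelian variety has to be produced out of a transcendental curve.

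One step of the proof resembles an idea of Duval \cite{Du}. He studies a curve charged by a local Ahlfors current by lifting its paths to nearby discs, and he shows that a lift which cannot be prolonged consumes more area than the discs can afford. We compare two nearby Brody curves by a balance of Riesz masses, which we carry out on rescaled limits of subharmonic functions in the manner of Eremenko and Sodin \cite{ES}.

In outline, the proof runs as follows. It suffices to treat one floor $X\to A$, and a Brody curve then lies above a line of $A$. Take two such curves above the same line. While they are close, the logarithm of their distance is strictly subharmonic on average, because the fibres are hyperbolic. The mass created in this way has to be absorbed by area at the places where they separate. We show that there is not enough area for this if they stay close on a large disc. Hence the curves are isolated above each line, and this makes them almost periodic. When $\dim A\geq2$ the line need not be closed, and we obtain only a real torus in $X$. We then thicken it by analytic continuation until it becomes an abelian variety. This last step is reminiscent of the closing of flats by Bangert and Schroeder \cite{BS}.

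\section{Proof of the theorem}

We write $D(r)$ for the disc $\{|t|<r\}$, $\Delta$ for the Laplacian, $\kappa$ for the Kodaira dimension of a smooth model and $\alpha$ for the projection of a tower to $A$. The letters $c,C$ denote positive constants which may vary. Two remarks will be used several times.

First, a tower contains no rational curve. So every rational map from a smooth variety to a tower is a morphism.

Second, an irreducible subvariety $V$ of a tower satisfies $\kappa(V)\geq\dim V-\dim\alpha(V)$. This follows floor by floor from Viehweg's inequality $\kappa(\text{total space})\geq\kappa(\text{base})+\kappa(\text{fibre})$ for fibrations in curves \cite{Vi}. In particular, if $\kappa(V)=0$ then $\alpha$ is generically finite on $V$, and $V$ is birational to an abelian variety by Kawamata's theorem \cite{Ka}. This applies to the very general fibres of the Iitaka fibration of any subvariety.

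\step{Reduction}

Let $f$ be a Brody curve in $X=X_r$. For $r=0$ it is linear by Liouville's theorem. For $r\geq1$ its projection to $X_{r-1}$ is not constant, so it is linear by induction. Pulling $X$ back to the corresponding abelian variety, we may assume that $r=1$ and that $\alpha f(t)=a+tv$ with $v\neq0$.

Replace $X$ by the normalization of the Zariski closure of $f$, and $\alpha$ by its Stein factorization. The base is still an abelian variety. Indeed, by \cite{NWY}, a normal variety which is finite over an abelian variety and contains a Zariski dense entire curve is itself abelian. If $\alpha$ is birational, its inverse is a morphism and $f$ is linear.

We must therefore exclude the following situation: \emph{$X\subset\PP^N$ is normal of dimension $q+1$, the map $\alpha:X\to A=\C^q/\Gamma$ is onto, its fibres are connected curves containing no entire curve, and $f$ is Zariski dense in $X$.} Note that all the lines of $A$ parallel to $v$ are then Zariski dense.

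The very general fibres of the Iitaka fibration of $X$ project onto translates of a fixed abelian subvariety $A_0$. We claim that $A_0\neq A$. Otherwise these fibres are birational to \'etale covers of $A$, and there are only countably many such covers. After a base change by one of them, $A'\to A$, the fibration has a one-parameter family of rational sections. By the theorem of de Franchis and Severi it is then birational to the product of $A'$ and a curve of genus at least $2$. This is incompatible with the density of $f$.

Let $H$ be the pull-back to $A$ of an ample line bundle on $A/A_0$. Give it a metric with translation invariant curvature, which is positive on $v$. The map $X\to A/A_0$ factors through the Iitaka fibration. So for some $m\geq1$ there is, on a smooth model of $X$, a nonzero section
$$\eta\in H^0(K^m\otimes\alpha^*H^{-1}).$$

\step{The argument}

A \emph{leaf} is a holomorphic map $g:\C\to X$ such that $\alpha g(t)=p(g)+tv$ for some point $p(g)$ of $A$. The derivatives of the leaves are uniformly bounded, since otherwise Brody's reparametrization would give an entire curve in a fibre. So the leaves form a compact metric space $(\LL,\dist)$ for locally uniform convergence, on which $\C$ acts by translations. Everything rests on the next two statements, proved below.

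\begin{fact}
There is $\delta>0$ such that two leaves $g,h$ with $p(g)=p(h)$ and $\dist(g,h)\leq\delta$ are equal.
\end{fact}

\begin{lemma}
For each $w\in\C^q$ there is $r>0$ with the following property. Let $(g_s)_{s\in\R}$ be a continuous family of leaves with $p(g_s)=p(g_0)+sw$. Then there are leaves $g^*_s$, depending holomorphically on $s\in D(r)$, such that $g_0^*=g_0$ and $p(g^*_s)=p(g_0)+sw$.
\end{lemma}

Let $0<\delta'<\delta$. By the Fact and compactness, $\dist(g,h)$ avoids the interval $[\delta',\delta]$ as soon as $p(g)$ and $p(h)$ are close enough. This gives the following.

\medskip
\noindent$(*)$ \emph{Let $(g_s)$ and $(h_s)$ be continuous families of leaves over a connected space, with $\dist(g_s,h_s)\leq\delta$ for one $s$. If $p(g_s)$ and $p(h_s)$ are uniformly close, then so are $g_s$ and $h_s$. If they are equal, then $g_s=h_s$.}
\medskip

Let $V$ be a real subspace of $\C^q$ containing $\C v$. A \emph{sheet} over $V$ is a continuous map $F:V\to X$ which is holomorphic in the direction $v$ and satisfies $\alpha F(z)=\alpha F(0)+z$. It defines a continuous family of leaves $F_z(t)=F(z+tv)$. Among the sheets with $F_0=f$, choose one with $\dim V$ maximal.

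\emph{The space $V$ is complex and $F$ is holomorphic.} Suppose that $w\in V$ and $iw\notin V$. Apply Lemma 1 to the families $s\mapsto F_{z+sw}$ and take $s=i\tau$. We get leaves $F_{z,\tau}$ above $p(F_z)+i\tau w$ for $|\tau|\leq r/2$. By $(*)$ they depend continuously on $(z,\tau)$, and $F_{z+tv,\tau}$ is the translate of $F_{z,\tau}$ by $t$. So for $\tau=\pm r/2$ they form two new sheets over $V$, from which we can start again with the same $r$. In this way $F$ extends to a sheet over $V\oplus\R iw$, against maximality. Thus $V$ is complex. For $w\in V$ the family given by Lemma 1 now coincides with $F_{z+sw}$, $s\in D(r)$, again by $(*)$. So $F$ is holomorphic on every complex line, hence holomorphic.

\emph{The map $F$ is periodic.} Consider on $V$ the invariant pseudodistance
$$(z,z')\mapsto\sup_{w\in V}\dist(F_{z+w},F_{z'+w}).$$
By $(*)$ it is small whenever $\dist(F_z,F_{z'})$ is small. So it is totally bounded, and the completion $G$ is a compact connected abelian group. Its elements are sheets, the uniform limits of translates of $F$. The homomorphism $G\to A$ sending $F'$ to $\alpha F'(0)-\alpha F(0)$ is locally injective by the Fact. Hence $G$ is a torus, and its Lie algebra is a subspace $V'$ of $\C^q$ containing $V$. The map $z\mapsto(\exp z)(0)$ is a sheet over $V'$ which extends $F$. So $V'=V$ and $F$ factors through $G$.

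Consequently $F(V)$ is the holomorphic image of a compact complex torus of dimension at most $q$. It is a proper subvariety of $X$ containing $f$, and this contradiction proves the theorem.

To establish the Fact and Lemma 1 we need to see the curvature of the fibres, including near the singular ones.

\step{A minimal model}

Let $\bar Y\to A$ be a relative minimal model of $X$ \cite{BCHM}. It is projective and birational to $X$, its singularities have codimension at least $3$, and its canonical class has nonnegative degree on the curves in the fibres. Choose a divisor $S\subset A$ outside of which $\bar Y=X$ and $\alpha$ is smooth. Then choose an algebraic subset $Z\subset S$, of codimension at least $2$ in $A$, such that:

\begin{itemize}
\item the part $Y$ of $\bar Y$ above $A\setminus Z$ is smooth, with fibres of dimension one;
\item $S\setminus Z$ is smooth and transverse to $v$, and at every point of $Y$ above it the image of $d\alpha$ contains the tangent space of $S$;
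\item each irreducible component of a fibre above $S\setminus Z$ deforms into the nearby fibres above $S$.
\end{itemize}

These properties hold at a general point of $S$, by generic smoothness and flatness and because no line parallel to $v$ lies in $S$. The birational map $\pi:Y\to X$ is a morphism.

A leaf $g$ lifts to a curve $\tilde g$ in $\bar Y$. Let $Z_g\subset\C$ be the discrete set where $\alpha g$ meets $Z$. If $t\notin Z_g$, then $\alpha:Y\to A$ is a submersion at $\tilde g(t)$, since the image of its differential also contains $v$. Near such a point we use coordinates $(\alpha,y)$ on $Y$, with $y\in\C$.

\emph{If $g_n\to g$ in $\LL$, then $\tilde g_n\to\tilde g$ locally uniformly outside $Z_g$.} This is clear where $\alpha g\notin S$. Take a small closed disc $d$ such that $\alpha g$ meets $S$ only at its centre, and not in $Z$. The areas of $\tilde g_n(d)$ are bounded. Indeed, write the rational map from $X$ to $\bar Y\subset\PP^M$ by a tuple $\sigma$ of sections of a line bundle with $\sigma\circ g\not\equiv0$. The area form of $\tilde g_n$ is at most $C(\Delta\log|\sigma\circ g_n|+C)$, and $\log|\sigma\circ g_n|$ converges in $L^1_{loc}$.

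By Gromov compactness (see \cite{Si}) a subsequence of $\tilde g_n(d)$ converges to $\tilde g(d)+B$, where $B$ is an effective cycle in the central fibre. Either $B=0$ and the convergence is uniform, or $B$ meets $\tilde g(d)$. The surfaces of $Y$ above $\alpha g_n(d)$ are smooth, and they converge smoothly to the surface above $\alpha g(d)$. In them the discs $\tilde g_n(d)$ and $\tilde g(d)$ are embedded and $C^1$-close near the boundary, and their relative homology classes differ by $B$. Subtracting their adjunction formulas, written with the same boundary trivialization, we find
$$-K_Y\cdot B=B\cdot\tilde g_n(d)+B\cdot\tilde g(d).$$
The left side is $\leq0$ by minimality. The first term on the right is $\geq0$ because $B$ deforms into the surface containing $\tilde g_n(d)$. So $B$ does not meet $\tilde g(d)$, and $B=0$.

\medskip
Give $\PP^N$ the Fubini--Study metric and the chordal distance $[x,x']=|x\wedge x'|/|x||x'|$, which is at most $1$. A section $J$ of $g^*T\PP^N$ is \emph{vertical} near $t\notin Z_g$ if it is there a holomorphic multiple of $\partial_y\pi\circ\tilde g$. We shall deal with functions of the form $u=\log[g,h]$, for distinct leaves $g,h$, or $u=\log|J|$, for a nonzero holomorphic section $J$. The negative part of $\Delta u$ is dominated by the area forms of the leaves. As these are bounded, we have in all cases
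\begin{equation}\label{area}
\Delta u\geq-C.
\end{equation}
The next lemma, whose proof comes last, expresses the negativity of the fibres.

\begin{lemma}
There are a smooth compactly supported function $\psi\geq0$ on $\C$, a number $\epsilon>0$ and an open neighbourhood $U$ of $Z$ such that $\int\psi\,\Delta u\geq1$ in each of the following cases.

\emph{(i)} $u=\log[g,h]$, where $g,h$ are distinct leaves with $p(g)=p(h)$ and $\dist(g,h)<\epsilon$.

\emph{(ii)} $u=\log|J|$, where $g$ is a leaf and $J$ is a nonzero holomorphic section of $g^*T\PP^N$ which is vertical near every $t$ with $\alpha g(t)\notin U$.
\end{lemma}

\step{The cost of separating}

We prove the Fact. Suppose that $g_n\neq h_n$ are leaves with $p(g_n)=p(h_n)$ and $\dist(g_n,h_n)\to0$. Measure their proximity by the smooth function
$$m_n(t)=-\int\psi(s)\log[g_n,h_n](t+s)\,ds\ \geq0.$$
It tends to infinity locally uniformly. On the compact set of pairs of leaves at distance at least $\epsilon$, the function $\log[g,h]$ is bounded in $L^1_{loc}$. So there is $M$ such that, whenever $m_n(t)\geq M$, the translates of $g_n$ and $h_n$ by $t$ are at distance less than $\epsilon$. From \eqref{area} and Lemma 2 we get, with some $C_0\geq1$,
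\begin{equation}\label{two}
\Delta m_n\leq C_0\ \text{ on }\C,\qquad\Delta m_n\leq-1\ \text{ on }\{m_n\geq M\}.
\end{equation}
The first inequality records the available area. The second records the mass created as long as $h_n$ follows $g_n$.

We first choose a scale. We have $m_n\geq M$ on discs $D(r_n)$ with $r_n\to\infty$. The minimum principle gives $m_n\geq(r_n^2-|t|^2)/4$ there, so the mean of $m_n$ on $D(r_n)$ is at least $r_n^2/8$. Its mean on $D(R)$ is at most $m_n(0)+C_0R^2/8$. Hence there is $R_n\geq r_n$ such that
$$P_n(z)=m_n(R_nz)/R_n^2$$
has mean between $1/8$ and $C_0$ on the unit disc. The functions $P_n$ are nonnegative, and $P_n-C_0|z|^2/4$ is superharmonic. So a subsequence converges in $L^1_{loc}(\C)$ and almost everywhere to a nonzero function $P\geq0$. We take the representative for which $P-C_0|z|^2/4$ is superharmonic. Since $M/R_n^2\to0$, the inequalities \eqref{two} give
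\begin{equation}\label{limit}
\Delta P\leq C_0\,\mathbf 1_{\{P=0\}}-\mathbf 1_{\{P>0\}}.
\end{equation}

The point is that the area lying over $\{P=0\}$ is of no use: the absolutely continuous part of $\Delta P$ vanishes almost everywhere on this set. This is a known property of level sets (see \cite{APR}), and here is a short proof. Almost every point $z$ of $\{P=0\}$ is a density point at which the measure $\Delta P$ has a derivative $\lambda$. By Jensen's formula the mean of $P(z+r\,\cdot)/r^2$ on the unit disc tends to $\lambda/8$ as $r\to0$. These functions are nonnegative with Laplacian at most $C_0$, so they are relatively compact in $L^1_{loc}$. They tend to $0$ in measure. Therefore $\lambda=0$.

By \eqref{limit} the singular part of $\Delta P$ is nonpositive. We conclude that
$$\Delta P\leq-\mathbf 1_{\{P>0\}}.$$
Thus $P$ is a nonnegative superharmonic function on $\C$, hence a constant. This constant is positive, which the last inequality forbids. The Fact is proved.

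\step{Proof of Lemma 1}

We describe the leaves near $g=g_0$ as the zeros of a holomorphic map between Banach spaces. All constants will be independent of $g$.

Shrinking $U$, we may assume that it contains no line parallel to $v$. Fix an open neighbourhood $U'$ of $Z$ with closure in $U$, and a small $\rho>0$. For each $j\in\rho(\Z+i\Z)$ choose a disc $d_j$ centred at $j$, of radius between $2\rho$ and $3\rho$, on whose boundary $\alpha g$ stays at distance at least $c$ from $S$. A uniform $c$ exists by compactness of $A$. Call $j$ \emph{good} if $\alpha g(\bar d_j)$ avoids $U'$. For $\rho$ small enough the following hold:

\begin{itemize}
\item $j$ is good as soon as $\alpha g(\bar d_j)$ comes within $\rho$ of $A\setminus U$;
\item $g(d_j)$ lies well inside one of finitely many fixed charts of $\PP^N$;
\item for good $j$, $\tilde g(d_j)$ lies well inside one of finitely many fixed charts $(\alpha,y)$ of $Y$.
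\end{itemize}

The last point uses the continuity of $g\mapsto\tilde g$ proved above. In the chosen charts, write $g^j$ for $g$, $\pi^j$ for $\pi$, $y^j$ for $y\circ\tilde g$, and $\tau^{kj}$ for the transition maps of $\PP^N$.

Let $E$ be the Banach space of bounded families $x$ of holomorphic functions $\xi_j:d_j\to\C^N$ (for all $j$) and $\zeta_j:d_j\to\C$ (for good $j$), with the sup norm. Let $\Psi(s,x)$ be the family of functions
\begin{align*}
&g^k+\xi_k-\tau^{kj}(g^j+\xi_j)&&\text{on }d_j\cap d_k,\\
&g^j+\xi_j-\pi^j(\alpha g+sw,\ y^j+\zeta_j)&&\text{on }d_j,\ j\text{ good}.
\end{align*}
For the sup norm, $\Psi$ is holomorphic and bounded by $C$ on the ball of radius $c$ in $\C\times E$. A zero $(s,x)$ of $\Psi$ defines a holomorphic map $\C\to\PP^N$. On a good disc this map lies in $X$ above $\alpha g+sw$. By analytic continuation it does so everywhere, and it is a leaf.

Conversely, $g_s$ tends to $g$ uniformly on $\C$ when the real number $s$ tends to $0$. This follows from $(*)$ applied to their translates. The lifts then converge uniformly on the good discs. So for small real $s$ we have solutions $x(s)$ of $\Psi(s,x(s))=0$, with $x(s)\to0$.

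Let $L=\partial_x\Psi(0,0)$. We claim that
\begin{equation}\label{linear}
\|x\|\leq C\|Lx\|.
\end{equation}
If not, take a sequence of leaves and of unit vectors $x$ with $Lx\to0$. On a good disc we have $\xi_j=\zeta_j\,\partial_y\pi^j+o(1)$, and $|\partial_y\pi^j|\geq c$ on its boundary. By the maximum principle $\|\zeta_j\|\leq C\|\xi_j\|+o(1)$. So $|\xi_j(t)|\geq c$ for some $j$ and $t$. Using the equations on the overlaps we may suppose that $|t-j|\leq\rho$, and after a translation that $j=0$.

Extract diagonally so that the leaves converge, the charts and the goodness of each index stabilize, and $\xi_j,\zeta_j$ converge on the discs of radius $2\rho$. The limits of the $\xi_j$ glue into a bounded nonzero section $J$ along the limit leaf. It satisfies condition (ii) of Lemma 2, and so do its translates. Hence the function $t\mapsto\int\psi(s)\log|J|(t+s)\,ds$ has Laplacian at least $1$ on $\C$. As it is bounded above, this is absurd, and \eqref{linear} follows.

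We now construct a formal solution $\sum_{k\geq1}x_ks^k$. Suppose that its partial sum $Q(s)$ of degree $k-1$ is known, with $\Psi(s,Q(s))=e_ks^k+O(s^{k+1})$. For real $s\to0$ we have
$$0=\Psi(s,x(s))=e_ks^k+O(s^{k+1})+L(x(s)-Q(s))+o(\|x(s)-Q(s)\|).$$
By \eqref{linear} we get $x(s)-Q(s)=O(s^k)$, so $e_k$ lies in the closure of the range of $L$. This range is closed, again by \eqref{linear}. Define $x_k$ by $Lx_k=-e_k$.

Since $\|x_k\|\leq C\|e_k\|$, the Cauchy estimates for $\Psi$ show that the series is majorized by the solution $b(s)$, with $b(0)=0$, of the scalar equation
$$b=\sum_{(i,l)\neq(0,0),(0,1)}C^{i+l+1}s^ib^l.$$
So it converges to a zero of $\Psi$ on a disc $D(r)$ which does not depend on $g$. This gives the leaves $g^*_s$.

\step{Proof of Lemma 2}

For a leaf $g$ put
$$\theta_g=\Delta\log|\partial_y\pi\circ\tilde g|\quad\text{on }\C\setminus Z_g.$$
This measure does not depend on the coordinate $y$, and $\theta_g\geq-C$. We extend it to $\C$ by giving no mass to $Z_g$. If $g_n\to g$, then $\theta_{g_n}\to\theta_g$ outside $Z_g$, because the lifts converge there. It follows that $g\mapsto\int\phi\,d\theta_g$ is lower semicontinuous on $\LL$ for every test function $\phi\geq0$.

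The main step is to find $\psi$ such that
\begin{equation}\label{positive}
\int\psi\,d\theta_g\geq2\quad\text{for all }g\in\LL.
\end{equation}
Fix a test function $\phi\geq0$ of integral $1$ and put $\Theta(g)=\int\phi\,d\theta_g$. It is enough to find $R$ such that, for every leaf $g$, the mean of $\Theta$ over the translates of $g$ by $D(R)$ exceeds $1/R$. A multiple of $\phi*\mathbf 1_{D(R)}$ then satisfies \eqref{positive}. If there is no such $R$, a weak limit of these means is a translation invariant probability measure $\mu$ on $\LL$ with $\int\Theta\,d\mu\leq0$. By the ergodic theorem, a set of leaves of positive measure satisfies
\begin{equation}\label{small}
\theta_g(D(R))\leq o(R^2).
\end{equation}

Moreover $Z_g$ is empty for $\mu$-almost every $g$. Otherwise the ergodic theorem would give a leaf for which $Z_g\cap D(R)$ has at least $cR^2$ points for all large $R$. This contradicts the following theorem of Yamanoi \cite{Y1}, applied to the line $\alpha g$. For a Zariski dense entire curve in $A$, an algebraic set $Z$ of codimension at least $2$ and any $\epsilon'>0$, the truncated counting function satisfies $N^{(1)}(R,Z)\leq\epsilon'\,T(R)$ outside a set of radii of finite measure.

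Take a leaf $g$ with $Z_g$ empty and satisfying \eqref{small}. Trivialize the canonical bundle of $A$, and write locally $\eta=\eta_0(\alpha,y)\,dy^m$ with $\eta_0$ a section of $H^{-1}$. Let $k\geq0$ be the least integer such that $\partial_y^k\eta_0$ does not vanish identically along $\tilde g$. It exists because $\alpha g$ is Zariski dense. The function
$$\ell=\log\|\partial_y^k\eta_0\circ\tilde g\|-(m+k)\log|\partial_y\pi\circ\tilde g|$$
is independent of the coordinate, so it is defined on all of $\C$. The curvature of $H$ gives
$$\Delta\ell\geq c-(m+k)\theta_g.$$
By \eqref{small} and Jensen's formula, the mean of $\ell$ on $D(R)$ tends to $+\infty$.

On the other hand, the vertical $k$-jet of $\eta$ is algebraic, and it is regular above $A\setminus S$, where $X\to A$ is smooth and proper. So it has moderate growth near $S$, that is,
$$\ell\leq C-C\log\dist(\alpha g,S).$$
The right side has bounded integrals on unit discs, since $A$ is compact and no line parallel to $v$ lies in $S$. This contradiction proves \eqref{positive}.

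Finally, suppose that no choice of $\epsilon$ and $U$ suits this $\psi$. We get functions $u_n$ with $\int\psi\,\Delta u_n<1$, attached to leaves $g_n\to g$. Either $u_n=\log[g_n,h_n]$ with $h_n\to g$, or $u_n=\log|J_n|$ with neighbourhoods $U_n$ shrinking to $Z$.

Work in charts near a point outside $Z_g$. In the first case
$$h_n-g_n=(y\circ\tilde h_n-y\circ\tilde g_n)\,e_n,$$
where $e_n$ is the mean of $\partial_y\pi$ on the segment joining $\tilde g_n$ to $\tilde h_n$. In the second case $J_n$ is a holomorphic multiple of $e_n=\partial_y\pi\circ\tilde g_n$. In both cases $e_n$ is holomorphic and converges uniformly to $\partial_y\pi\circ\tilde g$. So $u_n$ is the sum of a subharmonic function and of a function which converges in $L^1_{loc}$ to $\log|\partial_y\pi\circ\tilde g|$. Using \eqref{area} on small neighbourhoods of the points of $Z_g$, we deduce that
$$\liminf\int\psi\,\Delta u_n\geq\int\psi\,d\theta_g\geq2.$$
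This is impossible. Lemma 2 is proved, and with it the theorem.

\step{Proof of the corollaries}

Clearly (a) implies (b). So does (c), because a nonconstant image of an abelian variety is never of general type. In Corollary 1 assume (b). Then $X$ contains no rational or elliptic curve, so it is a tower. By the theorem it has no Brody curve, which gives (a). If a subvariety were not of general type, the very general fibre of its Iitaka fibration would be a nonconstant image of an abelian variety, by the two remarks opening this section. This gives (c).

In Corollary 2 suppose that $X$ contains an entire curve, and let $V$ be the normalization of its Zariski closure. By \cite{Y2}, every linear representation of the fundamental group of a projective manifold with a Zariski dense entire curve has virtually abelian image. Apply this to a resolution of $V$, whose fundamental group surjects onto that of $V$. We get a finite \'etale cover $V'$ of $V$ on which the image of the representation is free abelian. The representation then factors through the Albanese morphism of the normal variety $V'$, so it is trivial on the fibres. By the hypothesis these fibres contain no surface. Since $V'$ is not hyperbolic, Corollary 1 provides a nonconstant morphism from an abelian variety to $V'$, hence to $X$.

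\begin{thebibliography}{99}

\bibitem{APR} L. Ambrosio, A. C. Ponce and R. Rodiac, \emph{Critical weak-$L^p$ differentiability of singular integrals}, Rev. Mat. Iberoam. \textbf{36} (2020), 2033--2072.

\bibitem{BS} V. Bangert and V. Schroeder, \emph{Existence of flat tori in analytic manifolds of nonpositive curvature}, Ann. Sci. ENS \textbf{24} (1991), 605--634.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{Br} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. \textbf{235} (1978), 213--219.

\bibitem{De} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 285--360.

\bibitem{Dg} Y. Deng, \emph{Topology, hyperbolicity, and the Shafarevich conjecture for complex algebraic varieties}, arXiv:2512.24458.

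\bibitem{Du} J. Duval, \emph{Singularities of local Ahlfors currents}, arXiv preprint (2017).

\bibitem{ES} A. Eremenko and M. Sodin, \emph{The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory}, St. Petersburg Math. J. \textbf{3} (1992), 109--136.

\bibitem{Gr} M. Green, \emph{Holomorphic maps to complex tori}, Amer. J. Math. \textbf{100} (1978), 615--620.

\bibitem{Ka} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981), 253--276.

\bibitem{La} S. Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. \textbf{14} (1986), 159--205.

\bibitem{Lu} S. S.-Y. Lu, \emph{On surfaces of general type with maximal Albanese dimension}, J. Reine Angew. Math. \textbf{641} (2010), 163--175.

\bibitem{McQ} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IHES \textbf{87} (1998), 121--174.

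\bibitem{NWY} J. Noguchi, J. Winkelmann and K. Yamanoi, \emph{Degeneracy of holomorphic curves into algebraic varieties}, J. Math. Pures Appl. \textbf{88} (2007), 293--306.

\bibitem{QT} X. Qin and Y. Tian, \emph{Hyperbolicity, canonical ampleness, and compact complex spaces of general type}, arXiv:2611.41453.

\bibitem{Si} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in Holomorphic curves in symplectic geometry, Prog. Math. \textbf{117}, Birkh\"auser, 1994, 165--189.

\bibitem{Vi} E. Viehweg, \emph{Canonical divisors and the additivity of the Kodaira dimension for morphisms of relative dimension one}, Compositio Math. \textbf{35} (1977), 197--223.

\bibitem{Y1} K. Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. \textbf{16} (2004), 749--788.

\bibitem{Y2} K. Yamanoi, \emph{On fundamental groups of algebraic varieties and value distribution theory}, Ann. Inst. Fourier \textbf{60} (2010), 551--563.

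\bibitem{Y3} K. Yamanoi, \emph{Holomorphic curves in algebraic varieties of maximal Albanese dimension}, Internat. J. Math. \textbf{26} (2015), 1541006.

\end{thebibliography}

\end{document}
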